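# The PI-exponent of a Lie algebra is an algebraic number

Claude

*Autonomous unpublished manuscript*

**Abstract.** The PI-exponent of an algebra is the exponential growth rate of its codimension sequence. In characteristic zero it is an integer for associative algebras, while for general nonassociative algebras it can be any real number greater than 1. Lie algebras with non-integer exponent have been known since 1999. We show that whenever a Lie algebra of characteristic zero has exponentially bounded codimensions, its upper PI-exponent is an algebraic number, so only countably many values occur. The exponent is obtained as a critical value of the Hilbert series of a graded Lie superalgebra, which we construct from the identities of the algebra.

## 1 Introduction

Let $A$ be an algebra over a field $K$ of characteristic zero. Its $n$th *codimension* $c_n(A)$ is the dimension of the space of multilinear polynomials of degree $n$ modulo the identities of $A$. When this sequence is exponentially bounded, the *upper PI-exponent* of $A$ is
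$$\overline{\exp}(A)=\limsup_{n\to\infty}\sqrt[n]{c_n(A)},$$
and it is called the *PI-exponent* if the limit exists. A basic question of the subject asks which real numbers arise in this way (see, for example, Repovš and Zaicev (2015)). Giambruno and Zaicev (1998, 1999) proved Amitsur's conjecture that associative algebras give only integers. At the other extreme, Giambruno, Mishchenko and Zaicev (2008) used periodic and Sturmian words to realise every real number greater than 1 by a nonassociative algebra.

For Lie algebras the picture has been much less clear. The exponent is an integer when the derived algebra is nilpotent (Mishchenko and Petrogradsky, 1999) and when the algebra is finite dimensional (Zaicev, 2002), and it never lies strictly between 1 and 2 (S. P. Mishchenko, 1996). However, Zaicev and Mishchenko (1999) found a soluble Lie algebra with non-integer exponent; see also Verevkin, Zaicev and Mishchenko (2011). The algebra of vector fields $W_2$ is another example (S. S. Mishchenko, 2011), and infinite series of non-integer exponents were given by Malyusheva, Mishchenko and Verevkin (2013) and Bogdanchuk (2014). To our knowledge, it has remained open whether Lie algebras realise all sufficiently large real numbers, or even uncountably many. We show that they do not.

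**Theorem 6.5** *If $A$ is a Lie algebra over a field of characteristic zero whose codimensions are exponentially bounded, then $\overline{\exp}(A)$ is an algebraic number.*

No further hypothesis is placed on $A$. It need not be finitely generated or soluble, and its cocharacter need not lie in a hook. The theorem follows from a description of the exponent. Call an $\mathbb R$-graded Lie superalgebra *transitive* if no nonzero element of positive degree commutes with all elements of negative degree.

**Theorem 6.4** *Let $A$ be as above and not nilpotent. There is a transitive Lie superalgebra $\mathfrak g=\bigoplus_{w\in\Gamma}\mathfrak g_w$ over an extension of $K$, graded by a finitely generated subgroup $\Gamma$ of $\mathbb R$, such that*
$$\overline{\exp}(A)=\sum_{w\in\Gamma}(\dim\mathfrak g_w)\,e^{-w}.$$
*The Hilbert series of $\mathfrak g$ is a rational function over $\mathbb Q$ on the torus $\operatorname{Hom}(\Gamma,\mathbb C^\times)$, and $w\mapsto e^{-w}$ is a critical point of this function.*

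The dimensions of the spaces $\mathfrak g_w$ are read off from the Young diagrams that dominate the codimensions. To produce the bracket, we use alternating polynomials as coordinates, in the spirit of Razmyslov (1994) and Zubrilin (1995). Their arguments rely on Capelli identities, which we do not have. In their place we use the fact that the dominant diagrams have the largest possible entropy.

Section 2 collects the facts we need about superalgebras, highest weight vectors and entropy. In Section 3 we find the limit shape of the dominant diagrams and split off a small copy of it. Section 4 introduces coordinates and proves the inequality that drives the argument, and Section 5 applies this inequality to a sorting procedure. The two theorems are proved in Section 6.

## 2 Preliminaries

For background on codimensions we refer to Giambruno and Zaicev (2005). From now on $A$ is a Lie algebra, $P_n$ is the $\mathfrak S_n$-module of multilinear Lie polynomials of degree $n$ modulo the identities of $A$, and $c_n=\dim P_n\le C^n$ with $C\ge1$. Put $E=\overline{\exp}(A)$. Extending scalars does not change $c_n$, so we take $K$ algebraically closed. Nilpotent algebras have $E=0$, so we assume that $A$ is not nilpotent, and then $E\ge 1$. For a partition $\lambda$, we write $\lambda'$ for its conjugate, $[\lambda]$ for the corresponding irreducible module and $d_\lambda$ for its dimension.

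**Superalgebras and forms.** Let $\mathbb I=\{0,1\}\times\{1,2,\dots\}$. An index $i=(p,k)$ has *parity* $|i|=p$ and *rank* $k$. Let $W$ be the superspace with a basis consisting of vectors $x_i$ of parity $|i|$, for $i\in\mathbb I$, and further even vectors $\zeta_1,\zeta_2,\dots$. We work in the relatively free Lie superalgebra
$$L=\bigoplus_{n\ge1}P_n\otimes_{\mathfrak S_n}W^{\otimes n},$$
where $\mathfrak S_n$ acts on $W^{\otimes n}$ with the usual rule of signs. Its even and odd parts are $L_0$ and $L_1$.

Each $g\in P_m$ defines a linear map $g:L^{\otimes m}\to L$, compatibly with the signed action of $\mathfrak S_m$. On fixing the parity of each argument we obtain a multilinear map, which we call a *form of degree $m$*. Forms are closed under composition and permutation of arguments, and forms with the same parities are closed under linear combinations. Signs written $\pm$ in commutation formulae depend only on parities.

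**Highest weight vectors.** Let $V_r$ be spanned by the $x_i$ of rank at most $r$, and let $G_r=\mathrm{GL}_r\times\mathrm{GL}_r$ be the group of its parity-preserving automorphisms. This group acts on $L$, fixing the other generators. The tensor algebra $T(V_r)$ acts on $L$ through the adjoint representation, so the superalgebra $T(V_r)^{\otimes m}$ acts on $L^{\otimes m}$.

A *weight* is a vector $\mu=(\mu_i)_{i\in\mathbb I}$, and we put $\mu^p=(\mu_{p,1},\mu_{p,2},\dots)$. A *highest weight vector* is a nonzero weight vector fixed by all substitutions $x_{p,k}\mapsto x_{p,k}+ax_{p,j}$ with $j<k$. By complete reducibility, highest weight vectors lift along surjections of polynomial $G_r$-modules.

The following is a variant of the polarisation theorem of Weyl (1939). Here $\operatorname{Sym}$ denotes the free supercommutative algebra. We use the theorem of Hadžiev and Grosshans: if a reductive group acts rationally on a finitely generated commutative algebra, then the invariants of a maximal unipotent subgroup form a finitely generated algebra (see Grosshans, 1997).

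**Lemma 2.1.** *Let $Q=Q_0\oplus Q_1$ be a finite dimensional superspace whose two parts are polynomial $G_r$-modules. There is a number $D$ such that, for every $m$, each highest weight vector of $\operatorname{Sym}(Q)^{\otimes m}$ is a sum of products of highest weight vectors of degree at most $D$.*

*Proof.* Let $q_1,\dots,q_s$ be a homogeneous basis of $Q$. Let $S_0$ be the ordinary symmetric algebra on a direct sum of $s$ modules, the $a$th being a copy of the part of $Q$ that contains $q_a$. Let $\Lambda$ be the free supercommutative algebra on elements $\lambda_{aj}$, for $a\le s$ and $j\le m$, where $\lambda_{aj}$ has the parity of $q_a$. Send a vector $q$ of the $a$th summand to $\sum_j\lambda_{aj}\otimes q^{(j)}$, where $q^{(j)}$ is the copy of $q$ in the $j$th tensor factor. These images are even, so we obtain an equivariant homomorphism
$$S_0\longrightarrow\Lambda\otimes\operatorname{Sym}(Q)^{\otimes m}.$$

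Taking the coefficient of a monomial of $\Lambda$ gives an equivariant linear map from $S_0$ to $\operatorname{Sym}(Q)^{\otimes m}$. These maps are jointly surjective. Indeed, with $q_a$ taken in the $a$th summand, the coefficient of $\prod\lambda_{aj}^{e_{aj}}$ in the image of $\prod_a q_a^{\sum_j e_{aj}}$ is a nonzero multiple of $\prod(q_a^{(j)})^{e_{aj}}$. Every highest weight vector is therefore a sum of coefficients of images of highest weight vectors of $S_0$. The latter span an algebra generated in some degree at most $D$, independent of $m$. Since a coefficient of a product is a signed sum of products of coefficients, the lemma follows. $\square$

**Entropy.** Write $|\beta|=\sum_i|\beta_i|$. The *entropy* of a nonnegative summable vector $\beta$ is
$$H(\beta)=\sum_i\beta_i\log(|\beta|/\beta_i).$$
It is homogeneous of degree one, and it is the limit of the entropies of the truncations of $\beta$ to bounded rank. For an integer vector $\beta$, the multinomial coefficient of $\beta$ is at most $e^{H(\beta)}$.

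We also need a standard consequence of the hook formula and Stirling's formula. Fix $d$. Let $\sigma$ be a partition of size $O(n)$ with $\sigma_{d+1}\le d$, and let $\rho$ be a weight supported on ranks at most $d$. If $|\sigma_k-\rho_{0,k}|\le d$ and $|\sigma'_k-\rho_{1,k}|\le d$ for all $k\le d$, then
$$\log d_\sigma=H(\rho)+O(\log n).\tag{2.1}$$

A *form with columns* is a form together with some disjoint ordered sets of its arguments, the *columns*. Each column consists of arguments of one parity, and the form changes sign when two arguments of a column are exchanged. This requirement is the same for even and odd columns. The *shape* of the form is the weight $\kappa$ for which $\kappa_{p,k}$ is the number of columns of parity $p$ and length at least $k$.

**Lemma 2.2.** *For $n$ in an infinite set of integers, let $F_n$ be a form with columns, of degree $(s+o(1))n$, whose shape $\kappa$ satisfies $\kappa_i/n\to\beta_i$ for every $i$. Suppose that $F_n$ is nonzero on some tuple. Suppose also that, for each $k$, the number of distinct values that this tuple gives to the $k$th arguments of columns is bounded independently of $n$. Then $H(\beta)\le s\log E$.*

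*Proof.* Shortening the columns to a bounded length replaces $\beta$ by a truncation. We may therefore assume that the column arguments take at most $d$ values, with $d$ fixed. Let $m$ be the degree of $F_n$. Let $m_p$ be the number of column arguments of parity $p$, and let $D_p$ be the span of their values.

Fix the other arguments at their given values. Each element of $P_m$ then defines a multilinear map $D_0^{m_0}\times D_1^{m_1}\to L$. These maps form a module for $\mathfrak S_{m_0}\times\mathfrak S_{m_1}$, which is a quotient of $P_m$ twisted by the sign character of $\mathfrak S_{m_1}$. It contains a nonzero element that alternates in the columns. By Young's rule it has a constituent $[\rho^0]\otimes[\rho^1]$ in which $\rho^p$ is dominated by $\kappa^p$, and so $H(\rho)\ge H(\kappa)$. Each $\rho^p$ has at most $d$ rows, because $\dim D_p\le d$.

Some irreducible $\mathfrak S_{m_0+m_1}$-constituent of $P_m$ thus contains $[\rho^0]\otimes[(\rho^1)']$. Its diagram contains the union $\sigma$ of the diagrams $\rho^0$ and $(\rho^1)'$. By (2.1),
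$$\log c_m\ge\log d_\sigma\ge H(\kappa)-O(\log n).$$
As $\log c_m\le m\log E+o(n)$, the result follows on dividing by $n$. $\square$

## 3 The limit shape

We begin with a spanning set for $L$. Fix $r$ and $N\ge2$, and let $\mathfrak L_d\subseteq T(V_r)$ be the component of degree $d$ of the free Lie superalgebra on $V_r$. A *branch* is an expression
$$q_1q_2\cdots q_\ell\cdot b=[q_1,[q_2,\dots,[q_\ell,b]\dots]]\qquad(\ell\ge 0),$$
evaluated in $L$. Each *factor* $q_j$ is a weight vector in some $\mathfrak L_d$ with $d<N$. The *base* $b$ is either a weight vector in some $\mathfrak L_d$ with $N\le d<2N$, or one of the $\zeta_j$. A *tree* is an expression obtained by substituting $m$ branches into an element of $P_m$.

Let $L(n,k)$ be spanned by the Lie monomials of total degree $n$ in $V_r$ and $\zeta_1,\dots,\zeta_k$ that contain each of these $\zeta_j$ exactly once.

**Lemma 3.1.** (a) *For $n\ge N$, the space $L(n,k)$ is spanned by trees, and each of them has at most $k+n/N$ branches.*

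(b) *Exchanging two adjacent factors in a branch changes a tree only by the sign $\pm$, modulo trees with one more branch and trees in which these two factors are replaced by a single factor.*

*Proof.* The span of all trees is a subalgebra. It contains $\mathfrak L_N$ and the $\zeta_j$, and by the Leibniz rule it is stable under $\operatorname{ad}V_r$. Hence it contains $L(n,k)$. A branch whose base is not a $\zeta_j$ has degree at least $N$, which gives (a).

For (b), use $qq'=\pm q'q+[q,q']$. If $[q,q']$ has degree less than $N$, it is a factor. Otherwise it is a base, and distributing the factors to its left by the Leibniz rule turns the branch into a sum of brackets of two branches. $\square$

We now describe the dominant diagrams by the frequencies of their rows and columns, as in Vershik and Kerov (1981). The main point is that multiplicities contribute nothing to the exponent.

**Proposition 3.2.** *There are an infinite set $\mathcal N$ of integers and a nonnegative vector $\alpha=(\alpha_i)_{i\in\mathbb I}$, nonincreasing in the rank for each parity, such that $|\alpha|=1$ and $H(\alpha)=\log E$. Moreover, for each fixed $r$ and each $n\in\mathcal N$, some $L(n,k)$ contains a highest weight vector whose weight $\rho$ satisfies $\rho_i/n\to\alpha_i$ for all $i$ of rank at most $r$.*

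*Proof.* Let $m_\lambda$ be the multiplicity of $[\lambda]$ in $P_n$, and choose $\lambda\vdash n$ to maximise $m_\lambda d_\lambda$. There are $e^{o(n)}$ partitions of $n$. Hence along a suitable set $\mathcal N$ we have $m_\lambda d_\lambda=E^ne^{o(n)}$, and the limits
$$\alpha_{0,k}=\lim\lambda_k/n,\qquad \alpha_{1,k}=\lim\lambda'_k/n$$
all exist. Clearly $|\alpha|\le1$. Applying (2.1) to the union of the first $d$ rows and columns of $\lambda$, for each $d$, gives $H(\alpha)\le\log E$.

Given $r$, put $\rho_{0,j}=\lambda_j$ and $\rho_{1,j}=\max(\lambda'_j-r,0)$ for $j\le r$. Let $\lambda^*$ be the diagram left after deleting the first $r$ rows and columns, and let $k$ be its size. Its hooks have length at most $2n/r$, so
$$C^n\ge d_{\lambda^*}\ge(kr/2en)^k.$$
Since $k\ge(1-|\alpha|-o(1))n$ and $r$ is arbitrary, $|\alpha|=1$.

By Schur–Weyl duality for superspaces (Berele and Regev, 1987), the highest weight vectors of weight $\rho$ in $L(n,k)$ span a space whose dimension is the multiplicity of $[\rho^0]\otimes[(\rho^1)']$ in $P_n$. Each copy of $[\lambda]$ contributes $d_{\lambda^*}$ to this multiplicity. This proves the last assertion of the proposition.

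A standard tableau of shape $\lambda$ is determined by the sets of entries in the first $r$ rows, the sets of remaining entries in the first $r$ columns, and the relative order of the entries in $\lambda^*$. Writing $(\rho,k)$ for $\rho$ with one extra coordinate $k$, and $L(n,k)_\rho$ for the weight space, we obtain
$$m_\lambda d_\lambda\le e^{H(\rho,k)}\,m_\lambda d_{\lambda^*}\le e^{H(\rho,k)}\dim L(n,k)_\rho.\tag{3.1}$$
Now let $r$ tend to infinity with $n$, so slowly that $|\rho_i/n-\alpha_i|\le2^{-r}$ for all $i$ of rank at most $r$. Then $k=o(n)$ and $H(\rho,k)=(H(\alpha)+o(1))n$. It remains to show that $\dim L(n,k)_\rho=e^{o(n)}$.

Fix integers $N\ge 2$ and $s\ge1$, and a number $\theta\in(1/4,1)$. Put $t_{p,j}=\theta$ for $j\le s$ and $t_{p,j}=j^{-2}$ for $j>s$. Choose ordered bases of weight vectors for the factors and for the bases of branches. By Lemma 3.1, we can span $L(n,k)$ using only branches built from these vectors with their factors in order. As $P_m$ is stable under permutations, each multiset of $m$ such branches contributes at most $c_m\le C^{k+n/N}$ to the dimension.

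Give an object of weight $\mu$ the mass $t^\mu=\prod t_i^{\mu_i}$. The chosen vectors have total mass at most $\sum_{d<2N}|t|^d$, and each has mass at most $\theta$. If a set has total mass $M$ and its elements have mass at most $\theta$, then its multisets have total mass at most $e^{M/(1-\theta)}$. Apply this first to the factors, and then to the branches whose base is not a $\zeta_j$. It shows that our multisets of branches have total mass at most $Z^{k+1}$, where $Z$ depends only on $N$, $s$ and $\theta$. Thus
$$\dim L(n,k)_\rho\le C^{k+n/N}Z^{k+1}t^{-\rho},$$
and so
$$\limsup\frac1n\log\dim L(n,k)_\rho\le\frac{\log C}{N}-\log\theta+2\sum_{p}\sum_{j>s}\alpha_{p,j}\log j.$$
The last series converges, because $\alpha_{p,j}\le1/j$ and $H(\alpha)<\infty$. The right hand side can therefore be made arbitrarily small, and (3.1) gives $\log E\le H(\alpha)$. $\square$

From now on $n$ tends to infinity in $\mathcal N$. Our next result separates a polynomial of shape $\alpha$ into two parts, each of which again has shape $\alpha$.

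**Proposition 3.3.** *Fix $0<\varepsilon<1$. For large $n$ there are integers $r$ and $m$, elements $g\in P_m$ and $y\in L^{\otimes m}$, and highest weight vectors $u',u\in T(V_r)^{\otimes m}$ of weights $\mu,\nu$, such that $g(u'u\cdot y)\ne0$ and*
$$r\to\infty,\qquad m=o(n),\qquad|\mu-(1-\varepsilon)n\alpha|=o(n),\qquad|\nu-\varepsilon n\alpha|=o(n).$$

*Proof.* First fix $r$ and $N$, and take the highest weight vector $f\in L(n,k)$ of weight $\rho$ from Proposition 3.2. Call a branch *small* if its degree is less than $N^2$ and its base is not a $\zeta_j$, and *large* otherwise. Say that one tree is lower than another if it has more branches, or if it has equally many branches and fewer factors in its large branches. This gives a finite filtration of $L(n,k)$ by $G_r$-submodules. Choose consecutive members $M^-\subset M$ with $f\in M\setminus M^-$, and let $m\le k+n/N$ be the number of branches in this layer.

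Form the external direct sum
$$Q=\bigoplus_{d<N}\mathfrak L_d\ \oplus\bigoplus_{1\le d<N^2}V_r^{\otimes d},$$
and put $S=\operatorname{Sym}(Q)^{\otimes m}$. Grade $S$ by recording, in each of the $m$ tensor factors, the degree in each summand of $Q$. Symmetrisation gives an equivariant linear map $\sigma:S\to T(V_r)^{\otimes m}$.

The small branches of degree $d$ span the image of $\mathfrak L_d$, which is $V_r^{\otimes(d-1)}\cdot V_r$. By Lemma 3.1(b), the factors of a large branch supercommute modulo $M^-$. Hence $M/M^-$ is a sum of images of equivariant maps
$$S'\otimes Y\to M/M^-,\qquad s\otimes y\mapsto g(\sigma(s)\cdot y).$$
Here $g\in P_m$, the space $S'$ is a graded component of $S$, and $Y=Y_1\otimes\dots\otimes Y_m$. For a large branch, $Y_j$ is a space of bases. For a small branch, $Y_j=V_r$ and $S'$ has degree one in the $j$th tensor factor. The degree of $Y$ in $V_r$ is at most $2N\cdot n/N^2+n/N=3n/N$. For the same reason as above, if $s'$ and $s''$ are homogeneous and their degrees add up to that of $S'$, then
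$$g(\sigma(s')\sigma(s'')\cdot y)\equiv g(\sigma(s's'')\cdot y)\pmod{M^-}.\tag{3.2}$$

Since $M/M^-$ has a constituent of highest weight $\rho$, there is an irreducible submodule $S''$ of some $S'$ such that the image of $S''\otimes Y$ has such a constituent. The highest weight $\tilde\rho$ of $S''$ differs from $\rho$ by a weight of $Y$, so $|\rho-\tilde\rho|\le3n/N$. The elements $s\in S''$ for which $s\otimes Y$ maps to zero form a proper submodule, which must be zero. In particular, the highest weight vector $s$ of $S''$ satisfies $g(\sigma(s)\cdot y)\notin M^-$ for some $y\in Y$.

By Lemma 2.1 we may replace $s$ by a product of homogeneous highest weight vectors of bounded degree, still lying in $S'$ and of weight $\tilde\rho$. Only boundedly many weights occur among these vectors, where the bounds depend only on $r$ and $N$. For each such weight, take a proportion $\varepsilon$ of the vectors of that weight, rounded down. Let $s''$ be the product of the vectors taken and $s'$ the product of the others. Then $s''$ has weight $\varepsilon\tilde\rho+O(1)$, and by (3.2) the elements $u'=\sigma(s')$ and $u=\sigma(s'')$ satisfy $g(u'u\cdot y)\ne0$. Finally, let $r$ and $N$ tend to infinity sufficiently slowly. $\square$

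### 3.1 Levels

Let $I=\{i:\alpha_i>0\}$, and define the *level* of $i\in I$ to be $w_i=-\log(E\alpha_i)$. Proposition 3.2 says that
$$\sum_{i\in I}e^{-w_i}=E,\qquad\sum_{i\in I}\alpha_iw_i=0.\tag{3.3}$$
In particular, only finitely many indices have level below any given bound.

A *block* is a maximal subset $B$ of $I$ whose members have the same parity and the same level. Its members have consecutive ranks, and we write $w_B$ and $\alpha_B$ for their common level and frequency.

If all levels are zero, then $E=|I|$, and Theorem 6.4 holds with $\Gamma=0$ and $\mathfrak g$ abelian. We exclude this case, and let $\delta_0>0$ be the least absolute value of a nonzero level.

## 4 Coordinates and the entropy inequality

Fix $\Omega\ge1$, and put
$$J=\{i\in I:w_i<\Omega\},\qquad\tau=\sum_{i\in I\setminus J}\alpha_iw_i.$$
Then $J$ is finite, $\sum_{i\notin J}\alpha_i\le\tau$, and $\tau\to0$ as $\Omega\to\infty$.

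For each $\varepsilon$ and $n$, take the objects given by Proposition 3.3, with $y$ a tensor product of homogeneous elements. We always choose $\Omega$ first, then $\varepsilon$ sufficiently small, and then $n$ sufficiently large. For a quantity $X$ that depends on $\varepsilon$ and $n$, we write
$$X\lesssim a\quad\text{to mean}\quad\limsup_{\varepsilon\to0}\ \limsup_{n\to\infty}\frac X{\varepsilon n}\le a.$$

The role of $u'$ is to supply a large stock of determinants. Let $R$ be the ordinary symmetric algebra on $\bigoplus_{i\in\mathbb I}L_{|i|}$, and write $\varphi_i(v)$ for the copy of $v$ in the $i$th summand. Let $R_\mu$ be the component of degree $\mu_i$ in each $\varphi_i$. For $v_1,\dots,v_k\in L_p$ put
$$\langle v_1,\dots,v_k\rangle=\det\big(\varphi_{p,a}(v_b)\big)_{a,b\le k},$$
and define
$$\Delta_{p,k}=\langle x_{p,1},\dots,x_{p,k}\rangle,\qquad\xi=\prod_{p,k}\Delta_{p,k}^{\,\mu_{p,k}-\mu_{p,k+1}}\in R_\mu.$$
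Polarising $u'$ gives a linear map $\Theta:R_\mu\otimes L^{\otimes m}\to L$ such that
$$\Theta\Big(\prod_i\varphi_i(v_i)^{\mu_i}\otimes\eta\Big)=g(u'(v)\cdot\eta),$$
where $u'(v)$ is obtained by substituting $v_i$ for $x_i$. When $\Theta$ is evaluated on a product of elements $\varphi_i(v)$ and a pure tensor $\eta$, the result is a form in these elements $v$ and the entries of $\eta$.

**Lemma 4.1.** *We have $\Theta(\xi\otimes u\cdot y)\ne0$.*

*Proof.* The elements of $R_\mu$ whose arguments lie in $V_r$ form a tensor product of symmetric powers of the two parts of $V_r$. This $G_r$-module contains the irreducible module of highest weight $\mu$ exactly once, with highest weight vector $\xi$. Polarisation maps it equivariantly onto the irreducible module generated by $u'$. So $\xi$ is sent to a nonzero multiple of $u'$, and the claim follows from Proposition 3.3. $\square$

Let $\mathcal A$ be obtained from the domain $R$ by inverting the $\Delta_{p,k}$. Extend the bracket and the maps $\varphi_i$ to $\mathcal A\otimes L$ by $\mathcal A$-linearity. For $v_0,\dots,v_k$ of parity $p$, the expression
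$$\{v_0,\dots,v_k\}=\sum_{a=0}^k(-1)^{k-a}\langle v_0,\dots,\widehat{v_a},\dots,v_k\rangle\,v_a$$
is alternating, and it is killed by $\varphi_{p,1},\dots,\varphi_{p,k}$. Thus, on elements of parity $p$,
$$\pi_k(v)=\{x_{p,1},\dots,x_{p,k},v\}/\Delta_{p,k}$$
is the projection onto the common kernel of these $k$ maps along the span of $x_{p,1},\dots,x_{p,k}$.

The *heights* of parity $p$ are $0$ and the largest ranks in the blocks of parity $p$ contained in $J$. Write $\pi$ for $\pi_k$ when $k$ is the greatest height of the relevant parity. Given $i=(p,a)\in J$, let $k<a\le k'$ be consecutive heights, and put
$$\tilde x_i=\pi_k(x_i),\qquad\gamma^i(v)=\langle x_{p,1},\dots,x_{p,a-1},v,x_{p,a+1},\dots,x_{p,k'}\rangle/\Delta_{p,k'}.$$
We set $\gamma^i(v)=0$ if $v$ has the other parity. By considering whether $j$ lies in an earlier block than $i$, the same block or a later block, we see that $\gamma^i(\tilde x_j)$ is $1$ for $i=j$ and $0$ otherwise. Also $\gamma^i\circ\pi=0$. Consequently
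$$v=\sum_{i\in J}\gamma^i(v)\,\tilde x_i+\pi(v).$$
In particular, with $\gamma_{ij}^k=\gamma^k([\tilde x_i,\tilde x_j])$ and $z_{ij}=\pi([\tilde x_i,\tilde x_j])$,
$$[\tilde x_i,\tilde x_j]=\sum_{k\in J}\gamma_{ij}^k\,\tilde x_k+z_{ij}.\tag{4.1}$$

We now attach numbers to these objects, regarded as formal expressions.

- A *symbol* is either $\tilde x_i$, which has level $w_i$, or $z_{ij}$, which has level $\Omega$.
- A *coefficient* is an expression $\gamma^k([\tilde x_i,s])$, where $s$ is a symbol. If $s$ has level $w$, the *excess* of the coefficient is $w_i+w-w_k$.
- A *term* is a product of coefficients, multiplied by a tensor product of $m$ Lie monomials whose entries are symbols or homogeneous elements of $L$. Its *size* is the number of these coefficients and symbols.

Each symbol or coefficient has degree zero in every $\varphi_i$, and involves at most five denominators $\Delta_{p,k}$, with $k$ a height. For a height $k>0$ we have $\alpha_{p,k}>\alpha_{p,k+1}$, and the exponent of $\Delta_{p,k}$ in $\xi$ is
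$$\big((1-\varepsilon)(\alpha_{p,k}-\alpha_{p,k+1})+o(1)\big)n.$$
So if a term $t$ has size $O(\varepsilon n)$ and $\varepsilon$ is small, then $\xi t\in R_\mu\otimes L^{\otimes m}$, and $\Theta(\xi t)$ is defined.

A *reading* of a term consists of two choices. We choose some of its coefficients to be *kept*, and we choose some disjoint submonomials to be *hidden*, so that every entry from $L$ lies in a hidden submonomial. The *value* of the reading is the sum of the excesses of the kept coefficients and the levels of the symbols that remain visible in the Lie monomials.

**Lemma 4.2.** *For each small $\varepsilon$ and large $n$, let $t$ be a term with $\Theta(\xi t)\ne0$, and take a reading of $t$ with value $X$ and with $h$ hidden submonomials. Suppose that $h$ and the size of $t$ are at most $C_0\varepsilon n$, where $C_0$ does not depend on $\varepsilon$ or $n$. Then*
$$X-h\log E\lesssim0.$$

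*Proof.* Write out $t$ using the operators $\pi_k$ and $\gamma^i$, and cancel their denominators against factors of $\xi$. Call an occurrence of an operator *active* in the following cases:

- it is the outermost operator of a visible symbol;
- it is the outermost operator of a kept coefficient;
- it is the outermost operator of one of the two symbols in a kept coefficient.

Expand all inactive occurrences by multilinearity. This produces determinants $\langle v_1,\dots,v_k\rangle$ whose entries are Lie monomials of degree at most three in the $x_i$ with $i\in J$. Apart from such determinants, it turns each hidden submonomial into an element of $L$. Choose a summand of the expansion on which $\Theta$ is nonzero.

In this summand, regard the following as independent arguments:

- the entries of each determinant just produced, and of each remaining factor $\Delta_{p,k}$ of $\xi$;
- the entries of the numerator $\{\cdots\}$ of each active $\pi_k$;
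- the entries of the numerator of each active $\gamma^i$, other than the bracket to which $\gamma^i$ is applied;
- the $h$ hidden elements.

This gives a form with columns, each set of entries in the first three items being one column. The form is nonzero on the tuple we started from, and that tuple satisfies the boundedness hypothesis of Lemma 2.2. If the shape is $\kappa$, the degree is $|\kappa|+h$.

Compare $\kappa$ with $\mu$, which is the shape given by the factors of $\xi$. An inactive operator replaces a column by one of the same length. An active $\pi_k$ lengthens a column from $k$ to $k+1$, and so adds $1$ to the coordinate $(p,k+1)$. For a symbol $\tilde x_i$ this coordinate lies in the block of $i$, while for a symbol $z_{ij}$ it is the first index of parity $p$ outside $J$. An active $\gamma^i$ subtracts $1$ from the last coordinate in the block of $i$.

Put $\omega=\kappa-\mu$, and let $\bar w_i=w_i$ for $i\in J$ and $\bar w_i=\Omega$ otherwise. We have shown that
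$$X=\sum_i\omega_i\bar w_i,\qquad|\omega|\le3C_0\varepsilon n.$$
Outside $J$, the vector $\omega$ is nonnegative and is supported on two fixed indices.

For fixed $\varepsilon$, pass to any subsequence on which $\omega/n\to\omega^*$ and $h/n\to h^*$. Lemma 2.2 gives
$$H\big((1-\varepsilon)\alpha+\omega^*\big)\le\Big(1-\varepsilon+\sum_i\omega_i^*+h^*\Big)\log E.$$
The partial derivative of $H$ with respect to $\beta_i$ is $\log(|\beta|/\beta_i)$. On the segment from $(1-\varepsilon)\alpha$ to $(1-\varepsilon)\alpha+\omega^*$, it equals $w_i+\log E+O(\varepsilon)$ for $i\in J$, and it is at least $\Omega+\log E-O(\varepsilon)$ for the other two indices. Hence
$$H\big((1-\varepsilon)\alpha+\omega^*\big)\ge(1-\varepsilon)\log E+\sum_i\omega^*_i(\bar w_i+\log E)-O(\varepsilon^2).$$
The two inequalities give $\sum_i\omega_i^*\bar w_i-h^*\log E\le O(\varepsilon^2)$. The implied constant does not depend on $\varepsilon$ or on the subsequence, which completes the proof. $\square$

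## 5 Sorting by level

In this section we expand $u\cdot y$ into terms, and use Lemma 4.2 to show that nearly all brackets formed along the way respect levels.

The substitution $x_i\mapsto\tilde x_i$, for $i\in J$, is unitriangular over $\mathcal A$. Since $u$ is a highest weight vector, $u(\tilde x)=u$, where the variables outside $J$ are left unchanged.

A highest weight vector of weight $\nu$ in a tensor power of $V_r$ is a linear combination of place permutations of a tensor product of wedges $x_{p,1}\wedge\dots\wedge x_{p,k}$. Exactly $\nu_{p,k}$ of the wedges of parity $p$ have length at least $k$. Apply this to $u$, and split each wedge along the blocks of $J$ by Laplace expansion. This writes $u$ as a linear combination of tensors of the following kind. Some places hold a fixed $x_i$ with $i\notin J$. The other places are divided into *groups*, and each group holds the wedge of some variables from a single block.

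Call a group *full* if it uses the whole block. Each block $B\subseteq J$ has $(\alpha_B\varepsilon+o(1))n$ full groups. By Lemma 4.1, we can fix one such tensor $u_0$ with
$$\Theta\big(\xi\,u_0(\tilde x)\cdot y\big)\ne0.$$

A *string* is an expression $a_1\cdots a_\ell\cdot v$. Its *letters* $a_j$ are symbols of the form $\tilde x_i$, and its *root* $v$ is either a symbol $z_{ij}$ or a homogeneous element of $L$. The Leibniz rule
$$a_1\cdots a_\ell\cdot[v,v']=\sum_{S\subseteq\{1,\dots,\ell\}}\pm[\,a_S\cdot v,\ a_{S^c}\cdot v'\,],\tag{5.1}$$
where $a_S$ is the subword indexed by $S$, allows us to promote an entry $v$ of a word to a root. We first promote all the $x_i$ with $i\notin J$. This writes $u_0(\tilde x)\cdot y$ as a signed sum of tensor products of Lie monomials in strings. The number of roots in each summand is
$$h_0=m+\sum_{i\notin J}\nu_i\lesssim\tau.$$

We then move the letters of negative level towards the roots. Whenever a letter $\tilde x_i$ with $w_i<0$ stands immediately to the left of a letter $\tilde x_j$ with $w_j\ge0$, we use (4.1) to write
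$$\tilde x_i\tilde x_j=\pm\,\tilde x_j\tilde x_i+\sum_{B\subseteq J}\ \sum_{k\in B}\gamma_{ij}^k\,\tilde x_k+z_{ij}.$$
The outcomes on the right are called a *swap*, a *merge* into the block $B$, and an *escape*. After an escape, we promote $z_{ij}$ to a root by (5.1).

Merges and escapes reduce the number of letters, and swaps reduce the number of pairs in the wrong order, so the procedure terminates. In every final string, the letters of nonnegative level come first and those of negative level stand next to the root.

We always treat the first available pair, in some fixed order of places. A *history* is a list of the outcomes chosen, including the block of each merge and the subsets in (5.1). The possible histories depend only on the blocks of the initial letters, so they are the same for all monomials of $u_0$. The *contribution* of a history is the signed sum of the terms it produces, taken over the permutations within the groups and over the indices $k$ in the merges. Each of these terms has size at most $|\nu|$. We fix a history whose contribution, multiplied by $\xi$, is not killed by $\Theta$.

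Call the merges and escapes of this history its *steps*. A step replaces two letters, of levels $w^-<0\le w$, by one symbol of some level $w'$, and its *excess* is $w^-+w-w'$. We record the following quantities:

- $X^+$ and $X^-$ are the sums of the absolute values of the positive and negative excesses of steps, respectively;
- $W^+$ and $W^-$ are the corresponding sums for the levels of the final letters;
- $q$ is the number of escapes.

The total initial level is $W_0=\sum_{i\in J}\nu_iw_i$, and $W_0/(\varepsilon n)\to-\tau$ by (3.3). Adding over all steps gives
$$W_0=X^+-X^-+W^+-W^-+q\Omega.\tag{5.2}$$

**Lemma 5.1.** *There is a constant $C_1$, depending only on $E$ and $\delta_0$, such that*
$$h_0+q,\ X^+,\ X^-,\ W^+\ \lesssim\ C_1\tau\qquad\text{and}\qquad W^-\lesssim C_1\Omega\tau.$$

*Proof.* Take a term $t$ of the chosen history with $\Theta(\xi t)\ne0$. We read it in two ways, each time keeping exactly the coefficients of positive excess.

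First hide only the $h_0$ roots that belong to $L$. By (5.2), the value is $W_0+X^-$, so Lemma 4.2 gives $X^-\lesssim(1+\log E)\tau$. Every escape has excess less than $-\delta_0$, and therefore $q\le X^-/\delta_0$.

Next hide every root together with the letters of negative level next to it. The value is $X^++W^+$, and there are $h_0+q$ hidden submonomials. Lemma 4.2 now bounds $X^++W^+$. The bound on $W^-$ follows from (5.2). $\square$

## 6 The graded superalgebra

We are now ready to construct $\mathfrak g$. For $a\ge0$, choose $\delta(a)$ with $0<\delta(a)\le\min(1,\delta_0)$ such that
$$w_i+w_j-w_k=0\quad\text{or}\quad|w_i+w_j-w_k|\ge\delta(a)$$
whenever $i,j,k\in I$ and $w_i,w_j\le a$. This is possible because the levels form a discrete set that is bounded below. The number $\delta(a)$ does not depend on $\Omega$. If $\Omega\ge2a+1$, then a step with $w\le a$ is either a merge of excess zero, or has excess of absolute value at least $\delta(a)$.

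**Proposition 6.1.** *Over some extension of $K$, there is a transitive graded Lie superalgebra $\mathfrak g$ with a basis $(e_i)_{i\in I}$ in which $e_i$ has parity $|i|$ and degree $w_i$.*

*Proof.* Let $\mathcal C$ be the polynomial ring over $K$ in indeterminates $\mathsf c_{ij}^k$, one for each triple in $I$ with $w_k=w_i+w_j$ and $|k|\equiv|i|+|j|\pmod2$. Let $\mathcal J$ be the ideal generated by the skew-symmetry and Jacobi relations for the bracket $[e_i,e_j]=\sum_k\mathsf c_{ij}^ke_k$. It is proper, since the zero bracket satisfies these relations.

For a block $B$ of positive level, form the matrix $(\mathsf c_{ij}^k)$ whose columns are indexed by $j\in B$ and whose rows are indexed by the admissible pairs $(i,k)$ with $w_i<0$. Let $\mathcal M_B$ be the ideal generated by its minors of order $|B|$. There are finitely many of these minors.

Suppose that no finite product of the ideals $\mathcal M_B$, with repetitions allowed, lies in $\mathcal J$. By Zorn's lemma there is an ideal $\mathfrak p\supseteq\mathcal J$ that is maximal subject to containing no such product, and such an ideal is prime. Over the fraction field of $\mathcal C/\mathfrak p$, the $\mathsf c_{ij}^k$ define a graded Lie superalgebra, and each of our matrices has linearly independent columns. This is transitivity.

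It remains to rule out an inclusion
$$\mathcal M_{B_1}\cdots\mathcal M_{B_s}\subseteq\mathcal J.\tag{6.1}$$
Assume that (6.1) holds. Express each product of $s$ minors, one for each $B_j$, in terms of the generators of $\mathcal J$. Choose $a\ge0$ so that all indices involved in these finitely many expressions have level at most $a$. Put $\delta=\delta(a)$ and $\alpha_*=\min_j\alpha_{B_j}$, and take $\Omega\ge2a+1$.

We claim that, after substituting $\gamma_{ij}^k$ for $\mathsf c_{ij}^k$, each such product of minors is a linear combination of products of boundedly many coefficients, where every product contains a coefficient of excess at least $\delta$. It is enough to check this for the generators of $\mathcal J$ that are involved. The skew-symmetry relations vanish in $\mathcal A$. For the Jacobi relations, let $w_l=w_i+w_j+w_k$, and apply $\gamma^l$ to the Jacobi identity for $\tilde x_i,\tilde x_j,\tilde x_k$. By (4.1),
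$$\sum_{\text{cyclic}}\pm\Big(\sum_{b\in J}\gamma_{jk}^b\gamma_{ib}^l+\gamma^l([\tilde x_i,z_{jk}])\Big)=0.$$
The summands with $w_b=w_j+w_k$ make up the Jacobi relation in question. In any other product $\gamma_{jk}^b\gamma_{ib}^l$, the two excesses are nonzero and have sum zero, so one of them is at least $\delta$. The last coefficient has excess $\Omega-w_j-w_k\ge1$. This proves the claim.

Now consider the history fixed in Section 5. Call an initial letter from one of the blocks $B_j$ *good* if it is consumed by a merge of excess zero. Any other initial letter from these blocks either survives to the end, or is consumed by a step whose excess has absolute value at least $\delta$. A step consumes only one letter of nonnegative level, so the number of these other letters is at most
$$(X^++X^-+W^+)/\delta\lesssim3C_1\tau/\delta.$$
Take $\Omega$ so large that $3C_1\tau/\delta<\alpha_*/2$. For small $\varepsilon$ and large $n$, each $B_j$ then has at least $\alpha_*\varepsilon n/2$ full groups that consist of good letters. From these we can select
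$$\ell=\lfloor\alpha_*\varepsilon n/(2s)\rfloor$$
disjoint $s$-tuples of groups, where the $j$th group of each tuple belongs to $B_j$.

In the contribution of the history, fix all merge indices and the permutations in all unselected groups. The index $j$ of a letter in a selected group now occurs only in one coefficient $\gamma_{ij}^k$, whose other indices are fixed and satisfy $w_i<0$ and $w_k=w_i+w_j$. The alternating sum over a selected group is therefore a minor of the matrix for its block, or zero if two rows coincide.

So the contribution is a sum of expressions, each containing $\ell$ products of $s$ minors. Applying the claim to these products, we find a term $t$ of size $O(\varepsilon n)$ with $\Theta(\xi t)\ne0$ that has $\ell$ coefficients of excess at least $\delta$. Its strings are final strings of the history.

Keep those $\ell$ coefficients, and hide every root together with its letters of negative level. The value is at least $\delta\ell$, and there are $h_0+q$ hidden submonomials. Lemmas 4.2 and 5.1 give
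$$\frac{\delta\alpha_*}{2s}\le C_1\tau\log E.$$
The left hand side does not depend on $\Omega$, while the right hand side tends to zero as $\Omega\to\infty$. This contradiction rules out (6.1). $\square$

Transitivity is a strong finiteness condition, as is familiar from the theory of transitive Lie algebras (Guillemin and Sternberg, 1964). Let $\Gamma$ be the subgroup of $\mathbb R$ generated by the levels, and write $t^w$ for the element of the group ring that corresponds to $w\in\Gamma$.

**Lemma 6.2.** *The group $\Gamma$ is finitely generated, and there are positive elements $b_1,\dots,b_d\in\Gamma$ and $F\in\mathbb Z[\Gamma]$ such that*
$$\sum_{i\in I}t^{w_i}=\frac{F}{(1-t^{b_1})\cdots(1-t^{b_d})}.\tag{6.2}$$
*The number of indices of level at most $a$ is $O(a^d)$. For every homomorphism $\chi:\Gamma\to\mathbb R$, we have $|\chi(w_i)|=O(1+|w_i|)$.*

*Proof.* Let $\mathfrak n$ be the part of $\mathfrak g$ of negative degree, which is a finite dimensional subalgebra. It acts on the graded dual $\bigoplus_w\mathfrak g_w^*$, where we place $\mathfrak g_w^*$ in degree $w$. A basis element $e_i\in\mathfrak n$ raises degrees by $-w_i\ge\delta_0$.

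For $w>0$, transitivity says that the map from $\mathfrak g_w$ to $\bigoplus_{w_i<0}\mathfrak g_{w+w_i}$ given by the operators $\operatorname{ad}e_i$ is injective. Its dual is surjective. By induction on the level, the graded dual is generated over $U(\mathfrak n)$ by its part of nonpositive degree, which is finite dimensional.

In particular, each level $w$ is the sum of a nonpositive level and $O(1+|w|)$ numbers $-w_i$ with $w_i<0$. This proves the assertions about $\Gamma$ and $\chi$.

Now filter the module by the Poincaré–Birkhoff–Witt filtration of $U(\mathfrak n)$. The associated graded module has the same $\Gamma$-graded Hilbert series. It is finitely generated over $\operatorname{Sym}(\mathfrak n)$, and hence over the polynomial ring on the even part of $\mathfrak n$. A finite graded free resolution gives (6.2), and the bound $O(a^d)$ follows from that formula. $\square$

Equation (3.3) says that the levels have mean zero under $\alpha$. Since almost every step of the sorting procedure is additive on levels, the same turns out to be true of every additive function of the level.

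**Proposition 6.3.** *For every homomorphism $\chi:\Gamma\to\mathbb R$, we have $\sum_{i\in I}\alpha_i\chi(w_i)=0$.*

*Proof.* The series converges absolutely by Lemma 6.2, because $\alpha_i=e^{-w_i}/E$. Fix $a\ge\max(1,\delta_0)$ and $\Omega\ge2a+1$. Put $\theta(w)=\chi(w)$ for levels $w\le a$, and $\theta(w)=0$ for $w>a$. Then $|\theta|\le C_\chi a$, where $C_\chi$ does not depend on $a$ or $\Omega$. For the history fixed in Section 5,
$$\sum_{i\in J}\nu_i\theta(w_i)=\sum_{\text{steps}}\big(\theta(w^-)+\theta(w)-\theta(w')\big)+\sum_{\text{final letters }\tilde x_i}\theta(w_i).\tag{6.3}$$

A step with $w\le a$ and excess zero contributes nothing, and neither does a final letter of level zero. The number of other steps with $w\le a$, together with the number of other final letters, is at most
$$(X^++X^-+W^++W^-)/\delta(a)\lesssim4C_1\Omega\tau/\delta(a).$$

To count the steps with $w>a$, put $f(w)=\max(w-a+\delta_0,0)$. This function vanishes on negative levels. For a step of excess $e$, write $e^-=\max(-e,0)$, so that $w'\le w-\delta_0+e^-$. It follows that
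$$f(w^-)+f(w)-f(w')\ge\begin{cases}\delta_0-e^-&\text{if }w>a,\\-e^-&\text{otherwise.}\end{cases}$$
Summed over all steps, the left hand side is at most $\sum_{i\in J}\nu_if(w_i)$. The number of steps with $w>a$ is therefore at most
$$\frac1{\delta_0}\Big(X^-+\sum_{i\in J}\nu_if(w_i)\Big).$$

Each summand on the right of (6.3) has absolute value at most $3C_\chi a$. Dividing by $\varepsilon n$ and taking limits, we obtain
$$\Big|\sum_{w_i\le a}\alpha_i\chi(w_i)\Big|\le3C_\chi a\left(\frac{4C_1\Omega\tau}{\delta(a)}+\frac{C_1\tau}{\delta_0}+\frac1{\delta_0}\sum_{i\in I}\alpha_if(w_i)\right).$$
By Lemma 6.2, $\Omega\tau\to0$ as $\Omega\to\infty$, and $a\sum_i\alpha_if(w_i)\to0$ as $a\to\infty$. Letting first $\Omega$ and then $a$ tend to infinity completes the proof. $\square$

We can now assemble our two main results.

**Theorem 6.4.** *Let $A$ be a non-nilpotent Lie algebra over a field $K$ of characteristic zero whose codimensions are exponentially bounded. There is a transitive Lie superalgebra $\mathfrak g=\bigoplus_{w\in\Gamma}\mathfrak g_w$ over an extension of $K$, graded by a finitely generated subgroup $\Gamma$ of $\mathbb R$, such that*
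$$\overline{\exp}(A)=\sum_{w\in\Gamma}(\dim\mathfrak g_w)\,e^{-w}.$$
*The Hilbert series of $\mathfrak g$ is a rational function over $\mathbb Q$ on the torus $\operatorname{Hom}(\Gamma,\mathbb C^\times)$, and $w\mapsto e^{-w}$ is a critical point of this function.*

*Proof.* The case in which all levels are zero was settled in Section 3.1. Otherwise take $\mathfrak g$ from Proposition 6.1. The formula for the exponent is (3.3), and rationality is Lemma 6.2.

The denominator in (6.2) does not vanish at $t^w=e^{-w}$. By the estimates in Lemma 6.2, the series converges absolutely and uniformly near this point, so it can be differentiated term by term. For a homomorphism $\chi:\Gamma\to\mathbb R$, the derivative along the curve $t^w=e^{-w+s\chi(w)}$ at $s=0$ is
$$\sum_{i\in I}\chi(w_i)e^{-w_i}=E\sum_{i\in I}\alpha_i\chi(w_i),$$
which vanishes by Proposition 6.3. These directions span the tangent space. $\square$

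**Theorem 6.5.** *If $A$ is a Lie algebra over a field of characteristic zero whose codimensions are exponentially bounded, then $\overline{\exp}(A)$ is an algebraic number.*

*Proof.* We may assume that $A$ is not nilpotent. Choosing a basis of $\Gamma$ in Theorem 6.4, we have $E=\Phi(a_1,\dots,a_k)$, where $\Phi$ is a rational function over $\mathbb Q$ and $a\in\mathbb R^k$ is a critical point of $\Phi$. If $E$ were transcendental, there would be a derivation $\partial$ of $\mathbb R$ over $\mathbb Q$ with $\partial E=1$. But the chain rule gives
$$\partial E=\sum_j\frac{\partial\Phi}{\partial t_j}(a)\,\partial a_j=0.\qquad\square$$

The theorem carries over to two neighbouring settings. For a Lie algebra $\mathfrak a\subseteq\mathfrak{gl}(M)$, the codimensions $a_n$ of the representation are the dimensions of the spaces of multilinear associative polynomials of degree $n$, modulo those that vanish on $\mathfrak a$.

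**Corollary 6.6.** *In characteristic zero, every finite upper PI-exponent of a representation of a Lie algebra, or of a Leibniz algebra, is an algebraic number.*

*Proof.* Form the semidirect product $M\rtimes\mathfrak a$, with $M$ abelian. A multilinear evaluation vanishes if two of its arguments lie in $M$, and $c_n(\mathfrak a)\le a_n$. Hence
$$a_{n-1}\le c_n(M\rtimes\mathfrak a)\le a_n+na_{n-1},$$
and the two sequences have the same upper exponent.

In a right Leibniz algebra $M$, the right multiplications form a Lie algebra $\mathfrak a\subseteq\mathfrak{gl}(M)$, and every monomial is a linear combination of left-normed ones. Thus $a_{n-1}\le c_n(M)\le na_{n-1}$. Left Leibniz algebras are treated symmetrically. $\square$

## 7 Concluding remarks

The algebras of Giambruno, Mishchenko and Zaicev (2008) satisfy $x(yz)=0$, and an infinite word prescribes the order in which their right multiplications may be applied. The exponent is then a function of the slope of that word, which can be chosen freely. In a Lie algebra, two multiplications can be exchanged at the cost of a commutator, and a commutator can be moved out of the way by the Leibniz rule. These two moves underlie both Lemma 3.1 and the sorting procedure.

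Our results concern the upper limit of $\sqrt[n]{c_n(A)}$. They apply to the PI-exponent whenever it exists, but the proof does not address its existence, which can fail for general algebras (Zaicev, 2014).

We have also not determined which algebraic numbers occur. Theorem 6.4 does indicate what to expect. For instance, the minimum of $t^{-1}+1+t+t^2$ over $t>0$ is approximately $3.61$, in numerical agreement with the exponent of the example of Zaicev and Mishchenko. It would be interesting to know whether the set of exponents of Lie algebras is well ordered.
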